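# A Phase Transition in the Convergence Complexity of the Spike-and-Slab Gibbs Sampler

Claude

*Autonomous unpublished manuscript*

## Abstract

Spike-and-slab priors are the standard Bayesian approach to variable selection, and their posteriors are usually explored by Gibbs sampling. Little is known about this chain when the sample size $n$, the dimension $p$ and the number of relevant predictors are all comparable, since the posterior is then neither log-concave nor concentrated on a few models. We analyze this regime for Gaussian designs, known error variance and data drawn from the model. Under a one-dimensional stability condition, we prove that the chain has a phase transition at the information-theoretic threshold of the estimation problem. On one side it converges from warm starts at a geometric rate that does not depend on the dimension, up to a vanishing error. On the other side it requires exponentially many iterations. For small noise we verify the condition and locate the transition just above the point where $n$ equals the expected number of relevant predictors. Both conclusions follow from a structure theorem for a general class of priors: the posterior splits into well-separated clusters, within which a dimension-free logarithmic Sobolev inequality holds up to an exponentially small error.

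## 1 Introduction

Bayesian variable selection is carried out largely by Markov chain Monte Carlo (MCMC), so its value in modern applications depends on how the chains behave as $n$ and $p$ grow. Rajaratnam and Sparks (2015) named this dependence *convergence complexity*. They showed that the Gibbs sampler for standard Bayesian regression has rate $p/(n+p-2)$. From an autocorrelation bound and simulations, they proposed the same rate for the Bayesian lasso, the elastic net and spike-and-slab regression. All of these chains would then be reliable whenever $p=O(n)$. Their simulations used Gaussian designs in which $n$, $p$ and the number of relevant predictors are comparable. We call this the *proportional regime*.

Much has since been learned about chains whose targets are log-concave or asymptotically normal. Examples include probit, logistic and lasso regression (Qin and Hobert, 2019; Lee and Zhang, 2024; Cui and Qin, 2025), hierarchical models (Ascolani and Zanella, 2024) and general log-concave targets (Ascolani et al., 2024).

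Spike-and-slab posteriors in the proportional regime have neither property. Most guarantees for them require the number of relevant predictors to be much smaller than $n$ (Yang et al., 2016; Kumar et al., 2025, 2026). In the proportional regime, Montanari and Wu (2024) give a polynomial-time sampler when $n/p$ exceeds a constant determined by a convexity condition. Fan et al. (2025) analyze Langevin dynamics under a logarithmic Sobolev inequality, which they verify under log-concavity, high noise or large sample size. Cui et al. (2024) reach the threshold of approximate message passing (AMP) with a diffusion sampler, in a smoothed and normalized divergence. Their Wasserstein bound assumes that the posterior covariance is bounded. None of these results determines when the Gibbs sampler converges quickly.

In this paper we show that the answer is governed by the fixed points of a scalar map. We hold the error variance fixed in order to isolate the model selection step. Under a stability condition on the map, the Gibbs sampler has a bounded convergence rate from warm starts if the fixed point that describes the Bayes risk is the largest one, and it is exponentially slow otherwise. The fast phase includes settings in which AMP is suboptimal. The underlying picture of the posterior has long been predicted in statistical physics (see Zdeborová and Krzakala, 2016).

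The proof uses stochastic localization (Eldan, 2013; Chen and Eldan, 2022) and the Thouless–Anderson–Palmer (TAP) free energy (Krzakala et al., 2014). These were combined for the Sherrington–Kirkpatrick model by El Alaoui et al. (2022), and functional inequalities with small additive errors were derived by localization in Huang et al. (2025). Our closest methodological predecessors are the recent sampling and mixing results for that model at high temperature (Davies et al., 2026a,b; Lee et al., 2026; Hou et al., 2026; Du et al., 2026; OpenAI, 2026). In particular, the use of the TAP free energy as an accurate surrogate along the localization path comes from Davies et al. (2026a). Our proof of local convexity follows the conditioning method of Celentano (2024) and Celentano et al. (2023). We add two steps. We start AMP at the true parameter and use its output to label clusters. We then show, by a backward martingale estimate inside each cluster, that the TAP approximation of the mean has bounded total error.

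Section 2 introduces the model and the scalar map. Section 3 gives the structure theorem, Section 4 applies it to the Gibbs sampler, and Section 5 discusses what remains open. All proofs are in the supplemental sections.

## 2 Preliminaries

### 2.1 Convergence Rates and Warm Starts

For a probability measure $\mu$ and $f\ge0$, let $\operatorname{Ent}_\mu(f)=\mu(f\log f)-\mu(f)\log\mu(f)$. If $f=d\nu/d\mu$, this is the relative entropy $\mathrm{KL}(\nu\|\mu)$, and $d_{\mathrm{TV}}(\nu,\mu)^2\le\mathrm{KL}(\nu\|\mu)/2$. A starting distribution $\nu$ is *$M$-warm* if $\nu\le M\mu$, in which case $\mathrm{KL}(\nu\|\mu)\le\log M$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm.

### 2.2 The Regression Model

Let $n/p\to\delta\in(0,\infty)$, let $\sigma^2>0$ be known, and suppose that

$$Y=X\beta+\varepsilon,\qquad X_{ij}\overset{\text{iid}}\sim N(0,1/n),\qquad \beta_j\overset{\text{iid}}\sim\pi_0,\qquad \varepsilon\sim N_n(0,\sigma^2I),\tag{2.1}$$

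with $X$, $\beta$ and $\varepsilon$ independent. We take

$$\pi_0(db)\propto\exp\{-b^2/2-W(b)\}\,db,\tag{2.2}$$

where $W$ and each of its derivatives are bounded. This class contains every finite normal mixture whose unique widest component is $N(0,1)$.

Let $\mu$ be the posterior of $\beta$ given $(X,Y)$. Probabilities of events concerning the data refer to (2.1). Unless stated otherwise, the positive constants $c$ and $C$ depend only on $(\pi_0,\sigma^2,\delta)$ and may change from line to line, and $p$ is sufficiently large.

### 2.3 The Scalar Problem and Its Fixed Points

Suppose that we observe $h=sb+\sqrt s\,Z$, where $b\sim\pi_0$ and $Z\sim N(0,1)$ are independent. Let $v=\operatorname{Var}(b\mid h)$ and $\operatorname{mmse}(s)=\mathbb Ev$. It is standard that $\operatorname{mmse}'(s)=-\mathbb Ev^2$. Define

$$\Gamma(s)=\frac1{\sigma^2+\operatorname{mmse}(s)/\delta},\qquad \mathcal R(s)=\frac\delta2(\sigma^2s-\log s)+\frac12\int_0^s\operatorname{mmse}(u)\,du.$$

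The map $\Gamma$ is strictly increasing, takes values in $(0,\sigma^{-2})$, and has derivative $\Gamma'=\Gamma^2\,\mathbb Ev^2/\delta$. Its fixed points are the critical points of $\mathcal R$. Let $s_-$ and $s_+$ be the smallest and largest fixed points, and let $s_*$ be a global minimizer of $\mathcal R$.

Since $\sigma^2s-\log s$ decreases on $(0,\sigma^{-2})$, the minimizers are nondecreasing in $\delta$. Hence $s_*$ is unique for all but countably many $\delta$. The point $s_-$ describes the risk of AMP, while $s_*$ describes the posterior in the following sense.

**Theorem 2.1** (Barbier et al., 2019, Theorem 2, for the linear model). *Suppose that $s_*$ is unique, and let $\beta'$ be a draw from $\mu$ that is independent of $\beta$ given the data. Then $|\beta\cdot\beta'|/p\to\mathbb Eb^2-\operatorname{mmse}(s_*)$ in probability.*

A value of $\delta$ at which $s_*$ jumps to $s_+$ is called the information-theoretic threshold. We always have $\Gamma'(s_+)\le1$. We assume that the inequality is strict and persists to the right of $s_+$.

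**Assumption 2.2.** $\Gamma'(s)<1$ for every $s\ge s_+$.

This condition involves only one-dimensional integrals. It is verified for spike-and-slab priors with small noise in Corollary 4.2.

## 3 Regression Models with Product Priors

We first describe the posterior itself.

**Theorem 3.1.** *Suppose that Assumption 2.2 holds. With probability at least $1-e^{-cp}$ there are finitely many sets $\mathcal C_i\subset\mathbb R^p$, called clusters, with the following properties, where $\mu_i=\mu(\cdot\mid\mathcal C_i)$.*

*(i) The clusters have total mass at least $1-e^{-cp}$ and pairwise distances at least $c\sqrt p$.*

*(ii) $\|\operatorname{Cov}(\mu_i)\|\le C$ for every $i$.*

*(iii) For every bounded, positive, continuously differentiable $f$,*
$$\sum_i\mu(\mathcal C_i)\operatorname{Ent}_{\mu_i}(f)\le C\int\frac{|\nabla f|^2}{f}\,d\mu+e^{-cp}\sup f.$$

*If $s_-=s_+$, there is only one cluster. If $s_*$ is unique, then $\max_i\mu(\mathcal C_i)$ converges in probability to $1$ when $s_*=s_+$ and to $0$ when $s_*<s_+$.*

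Part (iii) is a dimension-free logarithmic Sobolev inequality within clusters. It requires no convexity of the prior, and it allows $n<p$. It says that, apart from an exponentially small error, the only bottlenecks of the posterior are those between clusters.

## 4 Bayesian Model Selection

Now take the spike-and-slab prior of George and McCulloch (1993),

$$\beta_j\mid\tau_j\sim N(0,\tau_j),\qquad \mathbb P(\tau_j=1)=w=1-\mathbb P(\tau_j=\zeta),$$

where $w,\zeta\in(0,1)$. This prior has the form (2.2), and any other slab variance can be reduced to $1$ by rescaling $Y$. The Gibbs sampler first draws the $\tau_j$ independently given $\beta$ and then draws $\beta$ given $\tau$, according to

$$\begin{aligned}\mathbb P(\tau_j=1\mid\beta)&=\Big[1+\frac{1-w}{w\sqrt\zeta}\,e^{-(1/\zeta-1)\beta_j^2/2}\Big]^{-1},\\ \beta\mid\tau,Y&\sim N_p\big(\Sigma_\tau X^TY/\sigma^2,\ \Sigma_\tau\big),\end{aligned}\tag{4.1}$$

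where $\Sigma_\tau^{-1}=X^TX/\sigma^2+\operatorname{Diag}(\tau)^{-1}$. Let $P$ be the transition kernel of the marginal $\beta$ chain.

### 4.1 Convergence Rates

Our main result is the following dichotomy.

**Theorem 4.1.** *Consider the Gibbs sampler (4.1). Suppose that Assumption 2.2 holds and that $s_*$ is unique.*

*(a) If $s_*=s_+$, there are a constant $r=r(w,\zeta,\sigma^2,\delta)<1$ and a sequence $\eta_p\to0$ such that, with probability tending to one,*
$$\mathrm{KL}(\nu P^k\|\mu)\le r^k\,\mathrm{KL}(\nu\|\mu)+M^2\eta_p$$
*for all $k\ge0$, all $M\ge1$ and all $M$-warm $\nu$. If $s_-=s_+$, we may take $\eta_p=e^{-cp}$, and the probability is at least $1-e^{-cp}$.*

*(b) If $s_*<s_+$, then with probability tending to one there is a $3$-warm $\nu$ such that*
$$d_{\mathrm{TV}}(\nu P^k,\mu)\ge\tfrac12-ke^{-cp}\qquad\text{for all }k\ge0.$$
*Moreover, the norm of $P$ on mean-zero functions in $L^2(\mu)$ is at least $1-e^{-cp}$.*

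Thus, for fixed $M\ge3$ and a fixed tolerance below $1/2$, the number of iterations needed from $M$-warm starts is either bounded or exponential in $p$.

### 4.2 Location of the Phase Transition

For small noise the hypotheses can be checked by hand.

**Corollary 4.2.** *Fix $w\in(0,1/2]$, let $\sigma$ be sufficiently small in terms of $w$, and let $0<\zeta\le\sigma^3$. Then Assumption 2.2 holds for every $\delta\ge w+\sigma^{1/9}$. There is a threshold $\delta_c$ satisfying*
$$\frac{c_w}{\log(1/\sigma)}\le\delta_c-w\le\frac{C_w}{\log(1/\sigma)}$$
*such that conclusion (a) holds for every $\delta>\delta_c$, and conclusion (b) holds for all but countably many $\delta\in[w+\sigma^{1/9},\delta_c)$. Also, $s_-=s_+$ whenever $\delta$ exceeds a universal multiple of $w\log(1/w)$.*

The expected number of slab coefficients is $wp$. For small noise, slightly more observations than this suffice for a bounded rate, with no logarithmic factor. The slow phase also occurs with $p=O(n)$, where the rate $p/(n+p-2)$ would indicate no difficulty.

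### 4.3 Starting Values

When the fixed point is unique, a suitable starting value is inexpensive.

**Theorem 4.3.** *Suppose that Assumption 2.2 holds and $s_-=s_+$. There is a randomized procedure that uses a bounded number of products of $X$ or $X^T$ with a vector and $O(p)$ scalar function evaluations, and whose output has a law $\nu$ satisfying*
$$d_{\mathrm{TV}}(\nu P^k,\mu)\le C\sqrt p\;r^{k/2}+e^{-cp}\qquad\text{for all }k\ge1$$
*with probability at least $1-e^{-cp}$.*

From this starting value, $O(\log p)$ iterations give any inverse polynomial accuracy.

## 5 Discussion and Conclusions

### 5.1 Summary of Results

Under Assumption 2.2 the results may be summarized as follows.

| Fixed points | Posterior | Gibbs sampler |
|---|---|---|
| $s_-=s_+$ | One cluster | Bounded rate; $O(\log p)$ iterations from a computable start |
| $s_-<s_*=s_+$ | One dominant cluster | Bounded rate from warm starts |
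| $s_*<s_+$ | Many clusters of vanishing mass | At least $e^{cp}$ iterations from some warm start |

In the middle row, Bayes-optimal estimation is conjectured to be computationally intractable (see Celentano et al., 2023). Our result shows that any such difficulty lies in finding a warm start. In the last row, Theorem 3.1(iii) suggests that a single run may appear to have converged although it has visited only one cluster.

### 5.2 Limitations

We have assumed a Gaussian design, a correctly specified prior and a known $\sigma^2$. In particular, we do not treat the three-step chain that also updates $\sigma^2$. Assumption 2.2 can fail when the data carry little information, and our results then do not apply. Finally, because of its additive error, Theorem 4.1(a) does not bound the spectral gap or the convergence time from an arbitrary point.

# Supplemental Sections

## A Preliminaries

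We use Gaussian concentration, Dudley's inequality and the usual characterizations of subgaussian variables (Vershynin, 2018), as well as the Bakry–Émery and Holley–Stroock criteria (Bakry et al., 2014). Two further tools are as follows.

*Gordon's inequality* (see Thrampoulidis et al., 2015). Let $X$ be as in (2.1), and let $g\in\mathbb R^n$ and $g'\in\mathbb R^p$ be independent standard normal vectors. Let $u_i\in\mathbb R^p$, $a_j\in\mathbb R^n$ and $f_{ij}\in\mathbb R$ depend continuously on indices that range over compact sets. Then

$$\mathbb P\Big(\min_i\max_j\,[a_j\cdot Xu_i+f_{ij}]<x\Big)\le2\,\mathbb P\Big(\min_i\max_j\Big[\frac{|u_i|\,a_j\cdot g+|a_j|\,u_i\cdot g'}{\sqrt n}+f_{ij}\Big]\le x\Big).$$

*An entropy inequality.* A random vector $\xi$ is $K$-subgaussian if $\log\mathbb Ee^{\theta\cdot(\xi-\mathbb E\xi)}\le K|\theta|^2/2$ for all $\theta$. The variational formula for entropy then gives, for $f\ge0$,

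$$|\operatorname{Cov}(f,\xi)|^2\le2K\,\mathbb E(f)\operatorname{Ent}(f).\tag{A.1}$$

For $s\ge0$, let $\kappa_k(h,s)$ be the $k$th cumulant of the law proportional to $e^{hb-sb^2/2}\pi_0(db)$, and let $\langle\cdot\rangle$ denote expectation under that law. Put

$$v=\kappa_2,\qquad\alpha=\kappa_3/v,\qquad\chi=\kappa_4+2v^2-\kappa_3^2/v,$$

$$\varphi(m,s)=\sup_h\Big\{hm-\log\int e^{hb-sb^2/2}\pi_0(db)\Big\}-\frac{sm^2}2.$$

The first bound below shows that $h\mapsto m=\kappa_1(h,s)$ is a diffeomorphism of $\mathbb R$. We may therefore regard all these quantities as functions of $(m,s)$.

**Lemma A.1.** *Let $\ell=1+s$. Then $v\ge c/\ell$ and $v=\ell^{-1}+O(\ell^{-2})$. The functions $\alpha$ and $\chi$, and the first derivatives of $v$, $\alpha$ and $\chi$ in $(m,s)$, are $O(\ell^{-2})$. Moreover,*
$$\partial_m\varphi=h-sm=m+\langle W'\rangle,\quad\partial_m^2\varphi=1/v-s,\quad\partial_s\varphi=v/2,\quad\partial_mv=\alpha,\quad\partial_sv=-\chi/2.$$

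*Proof.* Up to a function of $s$, the logarithm of the normalizing constant is
$$h^2/(2\ell)+\log\mathbb Ee^{-W(h/\ell+Z/\sqrt\ell)}.$$
Hence $v=\ell^{-1}+O(\ell^{-2})$ and $\kappa_k=O(\ell^{-k})$ for $k\ge3$. The density is at least a constant multiple of the $N(h/\ell,1/\ell)$ density, so $v\ge c/\ell$.

At fixed $h$, the $s$-derivative of the logarithm of the normalizing constant is $-(\kappa_2+\kappa_1^2)/2$. Differentiating $k$ times in $h$ and changing variables to $(m,s)$ gives
$$\partial_m\kappa_k=\frac{\kappa_{k+1}}v,\qquad\partial_s\kappa_k=\frac{\alpha\kappa_{k+1}}2-\frac12\Big[\kappa_{k+2}+\sum_{i=1}^{k-1}\binom ki\kappa_{i+1}\kappa_{k-i+1}\Big].$$
The claims about $v$, $\alpha$ and $\chi$ follow. The derivatives of $\varphi$ follow from the envelope theorem, and $h=\ell m+\langle W'\rangle$ follows by integration by parts. ∎

## B Regression Models with Product Priors

Assumption 2.2 is in force throughout this section. Let $B$ be an independent standard Brownian motion in $\mathbb R^p$, and let $z_t=t\beta+B_t$. Given the data and this path up to time $t$, the law of $\beta$ is $\mu_{t,z_t}$, where
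$$\mu_{t,z}(db)\propto e^{z\cdot b-t|b|^2/2}\mu(db).$$

### B.1 The TAP Free Energy

Give points $x=(m,\gamma)\in\mathbb R^p\times(0,\infty)$ the norm $|x|^2=|m|^2+n\gamma^2$, and take gradients with respect to it. Define

$$F_{t,z}(x)=\sum_j\varphi(m_j,t+\gamma)+\frac t2|m|^2-z\cdot m+\frac{|Y-Xm|^2}{2\sigma^2}+\frac n2(\sigma^2\gamma-\log\gamma).$$

Let $v_j,\alpha_j,\chi_j$ be evaluated at $(m_j,t+\gamma)$. Put $D=\operatorname{Diag}(v)$ and $A=\gamma^2\sum_jv_j^2/n$. By Lemma A.1, the critical points are the solutions of

$$\Big(1+t+\frac{X^TX}{\sigma^2}\Big)m=z+\frac{X^TY}{\sigma^2}-\langle W'\rangle,\qquad\frac1\gamma=\sigma^2+\frac1n\sum_jv_j,\tag{B.1}$$

and the Hessian form in the direction $(u,\vartheta)$ is

$$Q(u,\vartheta)=u^TD^{-1}u-\gamma|u|^2+\frac{|Xu|^2}{\sigma^2}+\vartheta\,\alpha\cdot u+\vartheta^2\Big(\frac n{2\gamma^2}-\frac14\sum_j\chi_j\Big).$$

Call $x$ *$\rho$-regular* at time $t$ if $Q\ge\rho(|u|^2+n\vartheta^2)$ and $A\le1-\rho$ throughout the ball of radius $\rho\sqrt p$ about $x$. This property does not involve $z$. Strong convexity gives the following fact.

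**(R)** *If $x$ is $2\rho$-regular and $|\nabla F_{t,z}(x)|\le\rho^2\sqrt p$, then $F_{t,z}$ has exactly one critical point within $2\rho\sqrt p$ of $x$. That point is $\rho$-regular and lies within $|\nabla F_{t,z}(x)|/(2\rho)$ of $x$.*

Every critical point has $\gamma\in[c,\sigma^{-2}]$. Fix a compact interval $J\subset(0,\infty)$ containing this range in its interior. By Lemma A.1 there is a constant $T_0\ge\sup|W''|$ such that, for $t\ge T_0$, we have $Q\ge c(|u|^2+n\vartheta^2)$ and $A\le1/2$ on $\mathbb R^p\times J$. The derivative $\partial_\gamma F$ is negative at the left end of $J$ and positive at the right end. Thus for $t\ge T_0$ there is exactly one critical point, and it is $2\rho$-regular for all sufficiently small constants $\rho$.

### B.2 Local Convexity

For $t\le T_0$ and $z=z_t$, consider the AMP recursion, with $\omega^{-1}=0$,

$$\omega^i=Y-Xm^i+\gamma_{i-1}V_i\,\omega^{i-1},\qquad m^{i+1}=\kappa_1\big(z+\gamma_i(m^i+X^T\omega^i),\,t+\gamma_i\big),$$

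where $\gamma_i=1/(\sigma^2+V_i)$ and $V_{i+1}=\operatorname{mmse}(t+\gamma_i)/\delta$. If $s_-<s_+$, we use the *informed start* $m^0=\beta$, $V_0=0$. If $s_-=s_+$, we use the *blind start* $m^0=\kappa_1(z,t)$, $V_0=\operatorname{mmse}(t)/\delta$. The output after $k$ steps is $x^\circ=(m^{k+1},\gamma_k)$.

**Lemma B.1.** *There is $\rho>0$ such that for every $\eta>0$ and all sufficiently large $k$ the following holds. For each $t\in[0,T_0]$, with probability tending to one, $x^\circ$ is $8\rho$-regular and $|\nabla F_{t,z}(x^\circ)|\le\eta\sqrt p$.*

*Proof.* We have $\gamma_{i+1}=\Gamma(t+\gamma_i)$, and this sequence is strictly monotone. Since $\Gamma'(s)\to0$ as $s\to\infty$, Assumption 2.2 makes $\Gamma$ a strict contraction on a neighborhood of $[s_+,\infty)$. The informed sequence stays in $[s_+,\infty)$. The blind sequence dominates the one for $t=0$, which increases to $s_+$. In both cases $\gamma_i$ converges uniformly in $t$ to a limit $\gamma\ge s_+$. Put $V=1/\gamma-\sigma^2$. Below, $\approx$ permits errors that vanish on the natural scale as $p\to\infty$ and then $k\to\infty$.

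*Step 1: state evolution.* Let $e^i=\beta-m^i$ and $\psi^i=X^T\omega^i-e^i$. We use the state evolution theorem (Bayati and Montanari, 2011; Berthier et al., 2020), which gives the following limits for empirical distributions of rows, in probability and in the quadratic Wasserstein distance.

- The rows of $(\psi^0,\dots,\psi^k)$ are asymptotically centered normal with covariances $\lim\omega^i\cdot\omega^l/n$, and independent of the rows of $(\beta,z)$.
- The rows of $(\omega^0-\varepsilon,\dots,\omega^k-\varepsilon)$ are asymptotically centered normal with covariances $\lim e^i\cdot e^l/n$, and independent of the entries of $\varepsilon$.

For the informed start, the recursion begins with the product $X^T\varepsilon$, and we omit $e^0=0$ from all spans. Note that $m^{i+1}=\kappa_1(z+\gamma_i(\beta+\psi^i),t+\gamma_i)$. By induction,

$$e^i\cdot e^l/n\to V_i\wedge V_l,\qquad\omega^i\cdot\omega^l/n\to\sigma^2+V_i\wedge V_l.\tag{B.2}$$

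Indeed, under these covariances the noisier of two observations $\beta+\psi^i$ and $\beta+\psi^l$ is the other one plus independent noise. The next covariances then follow from orthogonality of conditional expectations.

By (B.2), $m^{k+1}\approx m^k$ and $\omega^k\approx\omega^{k-1}$, so

$$Y-Xm^{k+1}\approx(1-\gamma V)\omega^k=\sigma^2\gamma\,\omega^k.\tag{B.3}$$

At $x^\circ$ we have
$$\partial_mF=\gamma_k(m^k-m^{k+1})+X^T\big[\gamma_k\omega^k-(Y-Xm^{k+1})/\sigma^2\big]$$
and $\partial_\gamma F/n\to(V_{k+1}-V_k)/2$. This proves the gradient bound. Also, $A\approx\Gamma'(t+\gamma)\le1-c$.

*Step 2: conditioning.* Define linear maps by $\Phi_0e^i=\omega^i-\varepsilon$ and $\Psi_0\omega^i=\psi^i$ for $i\le k$. Set them to zero on the orthogonal complements of the two spans, and let $\Pi_e$ and $\Pi_\omega$ be the projections onto those complements. The limiting Gram matrices in (B.2) are nonsingular because the $V_i$ are distinct.

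State evolution and Gaussian integration by parts give
$$\psi^l\cdot e^i=-\gamma_{i-1}V_i\,\omega^l\cdot\omega^{i-1}+o(n),\qquad(\omega^l-\varepsilon)\cdot\omega^i=e^l\cdot e^i+o(n).$$
Hence $\Psi_0^Te^i=-\gamma_{i-1}V_i\omega^{i-1}+o(\sqrt n)$ and $\Phi_0^T\omega^i=e^i+o(\sqrt n)$. The recursion states that $Xe^i=\omega^i-\varepsilon-\gamma_{i-1}V_i\omega^{i-1}$ and $X^T\omega^i=\psi^i+e^i$. Therefore, in operator norm,
$$X=\Phi_0+\Psi_0^T+\Pi_\omega X\Pi_e+o(1).$$

The recursion accesses $X$ only through the products $Xe^i$ and $X^T\omega^i$. Given $(\beta,\varepsilon,z)$ and the iterates, the $X$ in $\Pi_\omega X\Pi_e$ may thus be replaced by an independent copy (Bayati and Montanari, 2011).

Normalize $|u|^2+n\vartheta^2=1$, and use $|Xu|^2/\sigma^2\ge\max_{|a|\le C}(2a\cdot Xu-\sigma^2|a|^2)$. Apply Gordon's inequality conditionally, with the minimum taken over $(u,\vartheta)$ and over the point at which $Q$ is evaluated. It then suffices to bound $Q$ from below after replacing $a\cdot Xu$ by $a\cdot\Phi(u)+u\cdot\Psi(a)$, where
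$$\Phi(u)=\Phi_0u+|\Pi_eu|\,\Pi_\omega g/\sqrt n,\qquad\Psi(a)=\Psi_0a+|\Pi_\omega a|\,\Pi_eg'/\sqrt n.$$

*Step 3: the lower bound at $x^\circ$.* Write $\omega=\omega^k$, $\psi=\psi^k$, $e=e^{k+1}$ and $d=e+\psi$. Then $|\Phi(u)|\approx|u|$, $\Phi(u)\cdot\omega\approx u\cdot e$ and $|\omega|^2\approx n/\gamma$. Let $a_1$ be $\gamma$ times the component of $\Phi(u)$ orthogonal to $\omega$, so that
$$|a_1|^2\approx\gamma^2\big[|u|^2-\gamma(u\cdot e)^2/n\big].$$
Choose $a=a_1-\vartheta\omega/2$ and put $\xi=\Psi(a_1)$. Then $\Psi(a)=\xi-\vartheta\psi/2$.

Up to a negligible error, $\sqrt n\,\xi$ is a linear combination of $\psi^0,\dots,\psi^k,g'$ with coefficients in a compact set. Since $a_1\perp\omega$, its entries are asymptotically $N(0,|a_1|^2)$ and independent of the rows of $(\beta,z,\psi)$, uniformly in $u$. With this choice of $a$, the modified form is approximately

$$u^TD^{-1}u+2u\cdot\Big[\xi+\frac\vartheta2(\alpha-d)\Big]-\frac{\gamma^2}n(u\cdot e)^2+V|a_1|^2+\vartheta^2\Big[\frac n{2\gamma^2}-\frac{n\sigma^2}{4\gamma}-\frac14\sum_j\chi_j\Big].\tag{B.4}$$

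In the limiting scalar model, $h=z+\gamma(b+\psi)$ with $\psi\sim N(0,1/\gamma)$. Given $h$, the variable $e=b-\kappa_1$ has mean zero and variance $v$. Together with integration by parts in $\psi$, this gives
$$\mathbb E\,ve^2=\mathbb Ev^2,\quad\mathbb E\,\kappa_3e=0,\quad\mathbb E\,ve\psi=-\mathbb Ev^2,\quad\mathbb E\,\kappa_3\psi=\mathbb E\kappa_4,\quad\mathbb E\,v\psi^2=\mathbb Ev/\gamma+\mathbb E\kappa_4.$$
Consequently,

$$\mathbb E\,v(\alpha-d)e=0,\qquad\mathbb E\big[v(\alpha-d)^2+\chi\big]=\mathbb Ev^2+\mathbb Ev/\gamma.\tag{B.5}$$

Complete the square in (B.4) with $\tilde u=u+D[\xi+\vartheta(\alpha-d)/2]$. By independence, $\xi^TD\xi\approx V|a_1|^2$, and the cross terms involving $\xi$ are negligible. By (B.5), $u\cdot e\approx\tilde u\cdot e$, and (B.4) is approximately
$$\tilde u^TD^{-1}\tilde u-\frac{\gamma^2}n(\tilde u\cdot e)^2+\frac{(1-A)\,n\vartheta^2}{4\gamma^2}.$$
Since $\gamma^2e^TDe/n\approx A$, the Cauchy–Schwarz inequality bounds this from below by approximately
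$$(1-A)\Big[\tilde u^TD^{-1}\tilde u+\frac{n\vartheta^2}{4\gamma^2}\Big].$$
Finally, $|D\xi|^2\approx A|a_1|^2/\gamma^2$, which is at most $A|u|^2$ up to a negligible error. Hence $|\tilde u|\ge(1-\sqrt A)|u|-C\sqrt n|\vartheta|$ up to such an error. The lower bound is therefore at least a constant $c$ that does not depend on $k$ or $t$.

*Step 4: nearby points.* At a point within $8\rho\sqrt p$ of $x^\circ$, keep the same $a$ and complete the square using the new $D$ and $\alpha$. The vectors $v,\alpha,\chi$ have bounded entries and change by $O(\rho)$ in root mean square, and $\gamma$ changes by $O(\rho)$. The limiting laws of the entries of $e$, $d$ and $\sqrt n\xi$ have fourth moments bounded independently of $k$ and $t$. By uniform square integrability, every normalized sum evaluated in Step 3 changes by an amount that tends to zero with $\rho$, uniformly in $k$ and $t$. The same is true of $A$. A sufficiently small $\rho$ completes the proof. ∎

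### B.3 Clusters

Fix $\rho$ small enough for Lemma B.1 and for the last paragraph of Section B.1. Fix $\eta\le\rho^2/2$ and a corresponding $k$.

Call $b\in\mathbb R^p$ *labelled* if $|b|\le C_0\sqrt p$, where $C_0$ is a large constant, and if the AMP output with $t=0$, $z=0$ and $m^0=b$ is $4\rho$-regular with gradient at most $\rho^2\sqrt p$. For the blind start, $m^0$ is left as defined and does not depend on $b$. The *label* of $b$ is the critical point of $F_{0,0}$ supplied by (R). It is $2\rho$-regular and lies within $\rho\sqrt p/4$ of the output. A *cluster* is the set of points sharing a label.

Distinct labels are at least $2\rho\sqrt p$ apart, so there are finitely many. All outputs have the same $\gamma$-coordinate, so the $m$-coordinates of distinct labels are at least $\rho\sqrt p$ apart. When $\|X\|\le C$, the output is Lipschitz in $b$, so distinct clusters are at least $c\sqrt p$ apart. For the blind start there is at most one cluster.

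**Lemma B.2.** *There is $\lambda>0$ such that, with probability at least $1-e^{-cp}$:*

*(a) the ball of radius $\lambda\sqrt p$ about $\beta$ lies in a single cluster;*

*(b) the label of $\beta$ extends to a continuous path $(x_t)_{t\ge0}$ of $2\rho$-regular critical points of $F_{t,z_t}$.*

*Proof.* Fix $t\le T_0$ and write $z_t=t\beta+\sqrt t\,Z$. The law of $(\sqrt nX,\beta,\varepsilon,Z)$ is a product measure with a dimension-free logarithmic Sobolev inequality. Hence the $\lambda\sqrt p$-neighborhood of any event of probability at least $1/2$ has probability at least $1-e^{-c\lambda^2p}$.

Apply this at each point of a grid of mesh $\lambda^2$ in $[0,T_0]$, to the event in Lemma B.1 intersected with $\|X\|\le C$ and $|\beta|,|\varepsilon|,|Z|\le C\sqrt p$. With probability at least $1-e^{-cp}$, the path $z_t$ also moves by at most $C\lambda\sqrt p$ within each grid interval.

On such bounded sets, $x^\circ/\sqrt p$ and $\nabla F(x^\circ)/\sqrt p$ are Lipschitz in $t$, in $X$ for the operator norm, and in $(m^0,Y,z)/\sqrt p$. The Lipschitz constants depend on $k$ but not on $p$. The Hessian and $A$ are Lipschitz in $(t,X)$. Thus, for small $\lambda$, the output is $4\rho$-regular with gradient at most $\rho^2\sqrt p$ for all $t\le T_0$ simultaneously. This remains true if the informed start is moved by at most $\lambda\sqrt p$.

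Part (a) follows because clusters are separated. Fact (R) supplies $x_t$ for $t\le T_0$, and its uniqueness and the implicit function theorem give continuity. For $t\ge T_0$, follow the unique critical point. ∎

### B.4 A Uniform Resolvent Estimate

For $v\in[0,C]^p$, put $D=\operatorname{Diag}(v)$, $\gamma=(\sigma^2+\sum_jv_j/n)^{-1}$ and $A=\gamma^2\sum_jv_j^2/n$. Define
$$K=X^TX/\sigma^2-\gamma I,\qquad S=I+D^{1/2}KD^{1/2},\qquad N=I-KD^{1/2}S^{-1}D^{1/2}.$$
When all $v_j>0$, the matrix $G=(D^{-1}+K)^{-1}$ satisfies $G=D^{1/2}S^{-1}D^{1/2}=DN=N^TD$.

**Lemma B.3.** *Fix $c_1>0$. With probability at least $1-e^{-cp}$,*
$$\sum_j\Big[(NN^T)_{jj}-\frac1{1-A}\Big]^2\le C$$
*simultaneously for all $v$ such that $A\le1-c_1$ and $S\succeq c_1I$.*

*Proof.* In the first two steps $v$ is deterministic and satisfies $A\le1-c_1$.

*Step 1: invertibility.* Let $|x|=1$ and $u=D^{1/2}x$. Apply Gordon's inequality to $x^TSx$ as before, now with $a=\gamma|u|g/\sqrt n$. The resulting lower bound is
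$$1+(\gamma-\sigma^2\gamma^2)|u|^2+2\gamma|u|\,u\cdot g'/\sqrt n=|\tilde x|^2,\qquad\tilde x=x+\gamma|u|D^{1/2}g'/\sqrt n.$$
Moreover, $|D^{1/2}\tilde x|\ge(1-\sqrt A)|u|$ and $|\tilde x|\ge1-C|u|$. These statements hold up to arbitrarily small constant errors outside an exponentially unlikely event. Hence $S\succeq c_2I$ with probability at least $1-e^{-cp}$, for some $0<c_2\le c_1$.

Define a truncation $\tilde N$ of $N$ by making two replacements. Replace $X$ by its Frobenius projection onto $\{\|X\|\le C\}$. Replace $S^{-1}$ by $f(S)$, where $f$ is smooth, compactly supported, and equal to $1/x$ on $[c_2/2,C']$ for a large $C'$.

Write $f(S)=\int\hat f(y)e^{iyS}dy$. Duhamel's formula bounds the first derivative of $f$ in both the operator and Frobenius norms, and gives $\|d^2f(S)[E_1,E_2]\|_F\le C\|E_1\|\|E_2\|_F$. By the product rule, $\tilde N$ is bounded in operator norm and $C$-Lipschitz in $X$ for the Frobenius norm. Also, the difference between the values of $\tilde N\tilde N^T$ at two vectors $v$ and $v'$ is $C\|\sqrt v-\sqrt{v'}\|_\infty$-Lipschitz in $X$.

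*Step 2: expectations.* By continuity we may assume that all $v_j>0$. We use truncated matrices, at the cost of exponentially small errors. Let $\Theta=X^TXG/\sigma^2$ and $g_i=\operatorname{tr}(G^i)/n$. Then

$$N-\gamma G+\Theta=I.\tag{B.6}$$

Gaussian integration by parts in the second factor $X$ of $\Theta$, using $dG=-G\,dK\,G$, gives
$$\begin{aligned}\mathbb E[(\sigma^2+g_1)\Theta_{jj}]&=\mathbb E\big[G_{jj}-(\Theta G)_{jj}/n\big],\\ \mathbb E[(\sigma^2+g_1)(\Theta G)_{jj}]&=\mathbb E\big[(G^2)_{jj}-g_2\Theta_{jj}-2(\Theta G^2)_{jj}/n\big].\end{aligned}$$

Since $G=N^TD$, every diagonal entry here is $v_j$ times a bounded Lipschitz function of $X$. These functions, like $g_1$ and $g_2$, have standard deviation $O(n^{-1/2})$. We replace them by their means, and write $\doteq$ for equality up to $O(n^{-1/2})$.

Let $\gamma'=1/(\sigma^2+g_1)$ and $y=\gamma'-\gamma$. Substitute the two identities into the diagonals of (B.6) and of (B.6) multiplied on the right by $G$. This yields
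$$(1+yv_j)N_{jj}\doteq1,\qquad(1+yv_j)(NN^T)_{jj}\doteq(1+\gamma'^2g_2)N_{jj}.$$
Since $N_{jj}=(S^{-1})_{jj}\in[c,C]$, we have $1+yv_j\in[c,C]$. Put
$$A'=\frac{\gamma'^2}n\sum_j\frac{v_j^2}{(1+yv_j)^2}.$$
From $g_2=\sum_jv_j^2(NN^T)_{jj}/n$ we get $(1+\gamma'^2g_2)(1-A')\doteq1$, so $A'\le1$. From $g_1=\sum_jv_jN_{jj}/n$ we get
$$y\Big[1-\frac{\gamma\gamma'}n\sum_j\frac{v_j^2}{1+yv_j}\Big]\doteq0.$$
By the Cauchy–Schwarz inequality, the bracket is at least $1-\sqrt{AA'}\ge c$. Thus $y\doteq0$ and $A'\doteq A$. We conclude that
$$\mathbb E(\tilde N\tilde N^T)_{jj}=\frac1{1-A}+O(n^{-1/2}).$$

*Step 3: uniformity.* For $|\theta|\le1$, let $\mathcal Z(v,\theta)=\sum_j\theta_j(\tilde N\tilde N^T)_{jj}$. By Step 1, the centered process has subgaussian increments for $Cn^{-1/2}$ times the metric $\|\sqrt v-\sqrt{v'}\|_\infty+|\theta-\theta'|$. The covering numbers of this metric at scale $\epsilon$ are at most $(C/\epsilon)^{2p}$. Dudley's inequality gives $\mathbb E\sup|\mathcal Z-\mathbb E\mathcal Z|\le C\sqrt{p/n}$.

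The supremum is $C$-Lipschitz in $X$, so it is at most a constant with probability at least $1-e^{-cp}$. Taking the supremum over $\theta$ and using Step 2 proves the lemma, since $\tilde N=N$ for the stated vectors $v$ when $\|X\|\le C$. ∎

### B.5 Accuracy of the TAP Approximation

Call a critical point *stable* if $Q\ge(\rho/2)(|u|^2+n\vartheta^2)$ and $A\le1-\rho/2$ at that point. There $D^{-1}+K$ dominates both $(\rho/2)I$ and $D^{-1}-\gamma I$. A convex combination of these two bounds gives $S\succeq\rho/(\rho+2\gamma)\,I$. Thus Lemma B.3 applies at every stable point, for all $t$, with a single $c_1$.

Fix data for which that lemma holds, $\|X\|\le C$ and $|Y|\le C\sqrt p$. For a cluster $\mathcal C$ of positive mass, let $m^{\mathcal C}(t,z)$ be the mean of $\mu^{\mathcal C}_{t,z}=\mu_{t,z}(\cdot\mid\mathcal C)$.

**Lemma B.4.** *Let $t_0\le T$ and $|z|\le T\sqrt p$ for a constant $T$, and let $x=(m,\gamma)$ be a critical point of $F_{t_0,z}$. Draw $\beta\sim\mu^{\mathcal C}_{t_0,z}$ and put $z_t=z+(t-t_0)\beta+B_{t-t_0}$. Suppose that, with probability at least $1-p^{-3}$, the ball of radius $\lambda\sqrt p$ about $\beta$ lies in $\mathcal C$ and $x$ extends to a continuous path of $\rho$-regular critical points of $F_{t,z_t}$, $t\ge t_0$. Then*
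$$|m^{\mathcal C}(t_0,z)-m|\le C_T.$$

*Proof. Step 1: an approximate evolution equation.* Write $\ell=1+t$. Near a stable point, the critical point $(\hat m,\hat\gamma)$ is a smooth function of $(t,z)$. Inverting the Hessian gives
$$R:=\nabla_z\hat m=G+\frac{G\alpha\alpha^TG}{4H},\qquad\nabla_z\hat\gamma=-\frac{G\alpha}{2H},$$
where
$$H=\min_uQ(u,1)=\frac n{2\gamma^2}-\frac14\sum_j\chi_j-\frac14\alpha^TG\alpha\ge\frac{\rho n}2.$$
We have $\|G\|\le C/\ell$ and $G^{-1}\succeq(\ell-C)I$. Hence, by Lemma A.1,

$$\|R\|\le\ell^{-1}+C\ell^{-2}.\tag{B.7}$$

The function $U=-F_{t,z}(\hat m,\hat\gamma)$ satisfies $\nabla_zU=\hat m$ and $\partial_tU=-(|\hat m|^2+\sum_jv_j)/2$. Taking the gradient of $\partial_tU+(\Delta U+|\nabla U|^2)/2$ gives

$$\partial_t\hat m+R\hat m+\tfrac12\Delta\hat m=\nabla\Lambda,\qquad\Lambda=\tfrac12\Big(\operatorname{tr}R-\sum_jv_j\Big).\tag{B.8}$$

We claim that $|\nabla\Lambda|\le C\ell^{-3}$. Let a dot denote the derivative in a unit direction of $z$. Then $|\dot{\hat m}|\le C/\ell$ and $\sqrt n|\dot{\hat\gamma}|\le C\ell^{-3}$. By Lemma A.1, the vectors $\dot v$, $\dot\alpha$ and $\dot\chi$ have Euclidean norm $O(\ell^{-3})$. Also,
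$$\dot G=N^T\dot DN+\dot{\hat\gamma}\,G^2,$$
which has operator norm $O(\ell^{-3})$. The derivative of $|G\alpha|^2/(4H)$ is therefore $O(\ell^{-3})$.

By (B.1), $\dot{\hat\gamma}=-\gamma^2\sum_j\dot v_j/n$. Write $(NN^T)_{jj}=(1-A)^{-1}+\epsilon_j$, and use $\operatorname{tr}G^2=\sum_iv_i^2(NN^T)_{ii}$. Then
$$\operatorname{tr}\dot G-\sum_j\dot v_j=\sum_j\dot v_j\Big[(NN^T)_{jj}-1-\frac{\gamma^2}n\operatorname{tr}G^2\Big]=\sum_j\dot v_j\Big[\epsilon_j-\frac{\gamma^2}n\sum_iv_i^2\epsilon_i\Big].$$
This is $O(\ell^{-3})$ because $\sum_j\epsilon_j^2\le C$ by Lemma B.3. The claim follows.

*Step 2: the backward estimate.* Continue $x$ along $z_t$ until the first time $t^*$ at which $t=p$ or one of the two stability inequalities becomes tight. By the implicit function theorem, this continuation is unique, adapted, and locally a smooth function of $(t,z_t)$.

The process $m^{\mathcal C}(t,z_t)$ is a bounded martingale, and $dz_t=m^{\mathcal C}(t,z_t)\,dt+d\bar B_t$ for a Brownian motion $\bar B$. By (B.8) and Itô's formula, $E_t=m^{\mathcal C}(t,z_t)-\hat m_t$ satisfies
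$$dE_t=-(RE_t+\nabla\Lambda)\,dt+d(\text{martingale}).$$
Let $I_t$ be the exponential of the integral over $[t_0,t]$ of the bound in (B.7), so that $I_t\le C(1+t)$. By convexity of the norm, $I_t|E_t|+\int_{t_0}^tI_s|\nabla\Lambda|\,ds$ is a submartingale up to $t^*$. Therefore

$$|E_{t_0}|\le C\,\mathbb E\big[(1+t^*)|E_{t^*}|\big]+C\int_0^\infty(1+t)^{-2}dt.\tag{B.9}$$

*Step 3: the terminal value.* By (B.1) and the boundedness of $\mathcal C$, the variable $(1+t^*)|E_{t^*}|$ has $L^2$ norm $O(p^{3/2})$. Events of probability $O(p^{-3})$ thus contribute $O(1)$ to (B.9). We may therefore assume that $t^*=p$, that $|B_{p-t_0}|\le2p$, and that $\mathcal C$ contains the ball of radius $\lambda\sqrt p$ about $\beta$.

Let $\bar m$ be the mean of the unconditioned measure $\mu_{p,z_p}$, which is $(p-C)$-strongly log-concave. By integration by parts, $\bar m$ satisfies the first equation of (B.1), with $W'$ averaged under $\mu_{p,z_p}$. It follows that $|\bar m-\beta|\le C$. By concentration, the complement of $\mathcal C$ has exponentially small mass, so $|m^{\mathcal C}(p,z_p)-\bar m|\le1/p$.

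The coordinate variances sum to $O(1)$ both under $\mu_{p,z_p}$ and in (B.1). Since $W'$ is Lipschitz, subtracting the two equations gives
$$(1+p)|\bar m-\hat m_p|\le C\big(|\bar m-\hat m_p|+1\big).$$
Hence $(1+p)|E_p|\le C$, and (B.9) proves the lemma. ∎

### B.6 Proof of Theorem 3.1

Part (i) and the statement for $s_-=s_+$ follow from Section B.3 and Markov's inequality.

*Subgaussianity and part (ii).* Let $\mathcal E$ be the event on which Lemmas B.2 and B.3 hold, $\|X\|\le C$, and $|Y|$ and $\sup_{t\le T_0}|z_t|$ are at most $C\sqrt p$. Fix $t_0\le T_0$. Condition on the data, the cluster $\mathcal C$ of $\beta$, and the path up to $t_0$, and write $z=z_{t_0}$. The conditional law of $\beta$ is $\mu^{\mathcal C}_{t_0,z}$. Outside an event of probability $e^{-cp}$, the conditional probability of $\mathcal E$ is at least $1-e^{-cp}$. The point $x_{t_0}$ is then determined by the conditioning, by uniqueness of continuation.

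Let $|\theta|\le\lambda'\sqrt p$. Since $\mathcal C$ is bounded, $\mu^{\mathcal C}_{t_0,z+\theta}\le e^{2C_0\lambda'p}\mu^{\mathcal C}_{t_0,z}$. For small $\lambda'$, the event $\mathcal E$ therefore retains probability at least $1-p^{-3}$ when $\beta$ is drawn from $\mu^{\mathcal C}_{t_0,z+\theta}$ instead. On $\mathcal E$, fact (R) gives a continuous path of $\rho$-regular critical points of $F_{t,z_t+\theta}$ within $|\theta|/(2\rho)$ of $x_t$. Applying Lemma B.4 at $z$ and at $z+\theta$ yields

$$|m^{\mathcal C}(t_0,z)-\hat m_{t_0}|\le C,\qquad|m^{\mathcal C}(t_0,z+\theta)-m^{\mathcal C}(t_0,z)|\le C(1+|\theta|).\tag{B.10}$$

The second bound also holds for $|\theta|>\lambda'\sqrt p$, because $\mathcal C$ is bounded. Integrating it bounds the centered cumulant generating function of $\mu^{\mathcal C}_{t_0,z}$ by $C(1+|\theta|^2)$. Hence this measure is $C$-subgaussian, outside an event of probability $e^{-cp}$, uniformly in $t_0\le T_0$.

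Take $t_0=0$, and discard the clusters of zero mass and those for which these conclusions fail. By Markov's inequality, with probability at least $1-e^{-cp}$ their total mass is at most $e^{-cp}$. This proves (ii).

*Part (iii).* Condition on the data. Write $\mu_t=\mu^{\mathcal C}_{t,z_t}$, where $\mathcal C$ is the cluster of $\beta$, and let $\mathcal H(t)=\mathbb E\operatorname{Ent}_{\mu_t}(f)$. An unlabelled $\beta$ contributes zero. Let $q(t)$ be the probability that $\mu_t$ is not $C$-subgaussian. By Markov's inequality we may assume that $\int_0^{T_0}q\le e^{-cp}$.

We have $d\mu_t(f)=\operatorname{Cov}_{\mu_t}(f,\beta)\cdot d\bar B_t$, and $\mu_t(f\log f)$ is a martingale. Every $\mu_t$ is $Cp$-subgaussian, and $\operatorname{Ent}_{\mu_t}(f)\le\sup f$. Itô's formula and (A.1) now give
$$\mathcal H'(t)=-\frac12\mathbb E\frac{|\operatorname{Cov}_{\mu_t}(f,\beta)|^2}{\mu_t(f)}\ge-C\mathcal H(t)-Cp\,q(t)\sup f.$$
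Thus $\mathcal H(0)\le C\mathcal H(T_0)+e^{-cp}\sup f$.

Conditioning on the cluster cannot increase the average entropy, and $\mu_{T_0,z}$ is $1$-strongly log-concave. The Bakry–Émery criterion therefore gives
$$\mathcal H(T_0)\le\mathbb E\operatorname{Ent}_{\mu_{T_0,z_{T_0}}}(f)\le\frac12\int\frac{|\nabla f|^2}f\,d\mu.$$
This proves (iii).

*Masses of the clusters.* We may assume that $s_-<s_+$ and that $s_*$ is unique. Put $q_+=\mathbb Eb^2-\operatorname{mmse}(s_+)$ and $q_*=\mathbb Eb^2-\operatorname{mmse}(s_*)$. Let $\beta'$ be a second posterior draw, and let $m$ and $m'$ be the $m$-coordinates of the labels of $\beta$ and $\beta'$. Given the data and the labels, the two draws are independent. By (ii) and (B.10), $\beta\cdot\beta'=m\cdot m'+O_{\mathbb P}(\sqrt p)$. Theorem 2.1 then gives $|m\cdot m'|/p\to q_*$.

Recall that $\rho$ does not depend on $\eta$ or $k$. Given any $\eta_0>0$, state evolution, (B.3) and $\sigma^2s_+<1$ allow us to choose $\eta$ and $k$ at the outset so that, with probability tending to one,
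$$\big||m|^2/p-q_+\big|\le\eta_0,\qquad|Y-Xm|\le\sigma\sqrt n.$$
The same bounds hold for $m'$, since $(X,Y,\beta')$ has the same law as $(X,Y,\beta)$.

If $s_*<s_+$, take $\eta_0<q_+-q_*$. Then $\mathbb P(m=m')\to0$, which means that $\sum_i\mu(\mathcal C_i)^2\to0$ in probability.

If $s_*=s_+$, then one of $|m-m'|^2$ and $|m+m'|^2$ is at most $3\eta_0p$ with probability tending to one. The second possibility would give $2|Y|\le2\sigma\sqrt n+C\sqrt{\eta_0p}$. For small $\eta_0$ this contradicts $|Y|^2/n\to\sigma^2+\mathbb Eb^2/\delta$. If also $3\eta_0<\rho^2$, the first possibility forces the two labels to coincide. Hence $\sum_i\mu(\mathcal C_i)^2\to1$ in probability. ∎

## C Bayesian Model Selection

**Proof of Theorem 4.1.** (a) Let $\mathcal C_1$ be the largest cluster, with mass $1-\eta$. Let $f\le M$ be a smooth positive probability density with respect to $\mu$. We claim that
$$\operatorname{Ent}_\mu(f)\le\mu(\mathcal C_1)\operatorname{Ent}_{\mu_1}(f)+3\eta M^2.$$
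If $\eta M>1/2$, this follows from $\operatorname{Ent}_\mu(f)\le\log M$. Otherwise $a=\mu_1(f)\in[1/2,2]$. We then split the bound $\operatorname{Ent}_\mu(f)\le\int[f\log(f/a)-f+a]\,d\mu$ over $\mathcal C_1$ and its complement, where the integrand is at most $3M^2$. Theorem 3.1 therefore gives

$$\operatorname{Ent}_\mu(f)\le C\int\frac{|\nabla f|^2}f\,d\mu+M^2\eta_p,\tag{C.1}$$

with $\eta_p$ and the probability as stated.

Let $f_k$ and $g_k$ be the densities of the $k$th iterates of $\beta$ and $\tau$ with respect to their posteriors. Then $g_k=\mathbb E(f_{k-1}\mid\tau)$ and $f_k=\mathbb E(g_k\mid\beta)$. Both are bounded by $M$, and $f_k$ is smooth and positive for $k\ge1$.

Let $q(b)=\mathbb P(\tau_j=\zeta\mid\beta_j=b)$, so that $q(b)\le Ce^{-cb^2}$. Differentiating (4.1) gives $\nabla f_k=\operatorname{Cov}(g_k,\xi\mid\beta)$, where
$$\xi_j=-(1/\zeta-1)\,\beta_j\big[\mathbf 1\{\tau_j=\zeta\}-q(\beta_j)\big].$$
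Given $\beta$, the $\xi_j$ are independent and centered. The bound on $q$ gives $\mathbb E(e^{c'\xi_j^2}\mid\beta)\le C$ for a small constant $c'$. Thus $\xi$ is conditionally $C$-subgaussian, and (A.1) gives $|\nabla f_k|^2/f_k\le C\operatorname{Ent}(g_k\mid\beta)$.

By Jensen's inequality, the chain rule for entropy and (C.1),
$$\operatorname{Ent}(f_{k-1})\ge\operatorname{Ent}(g_k)=\operatorname{Ent}(f_k)+\mathbb E\operatorname{Ent}(g_k\mid\beta)\ge(1+c)\operatorname{Ent}(f_k)-cM^2\eta_p.$$
Iterating with $r=1/(1+c)$ gives

$$\operatorname{Ent}(f_k)\le r^k\operatorname{Ent}(g_1)+M^2\eta_p.\tag{C.2}$$

This proves (a). Note that (C.2) requires only $g_1\le M$.

(b) By Theorem 3.1, with probability tending to one some union $\mathcal S$ of clusters has mass in $[1/3,1/2]$. Let $\mathcal S'$ be the union of the remaining clusters. The two sets are $c\sqrt p$ apart, and $\mu(\cdot\mid\tau)$ is Gaussian with covariance at most $I$. Gaussian concentration gives $\mu(\mathcal S\mid\tau)\mu(\mathcal S'\mid\tau)\le e^{-cp}$ for every $\tau$. Hence
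$$\int_{\mathcal S}P(b,\mathcal S^c)\,\mu(db)=\mathbb E\big[\mu(\mathcal S\mid\tau)\,\mu(\mathcal S^c\mid\tau)\big]\le e^{-cp}+1-\mu(\mathcal S\cup\mathcal S')\le2e^{-cp}.$$
The law $\nu=\mu(\cdot\mid\mathcal S)$ is $3$-warm, and a union bound gives $\nu P^k(\mathcal S^c)\le6ke^{-cp}$. This proves the first claim. The second follows by testing $P$ on $\mathbf 1_{\mathcal S}-\mu(\mathcal S)$. ∎

**Proof of Corollary 4.2.** Constants in this proof depend at most on $w$. In the scalar problem let $y=h/s$, $\pi=\mathbb P(\tau=1\mid y)$ and $u=1/s+\zeta$. Conditioning on $\tau$ gives
$$v\le\pi/s+\zeta+\pi(1-\pi)y^2.$$
The product of $\pi(1-\pi)$ and the density of $y$ is bounded both by $1$ and by the $N(0,u)$ density, and hence by the square root of the latter. Therefore $\mathbb E[\pi(1-\pi)y^{2i}]\le Cu^{i+1/4}$ for $i=0,1,2$. Since $\mathbb E\pi^2\le\mathbb E\pi=w$, for $s\ge1/\sigma$ we obtain
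$$\operatorname{mmse}(s)\le\frac{w+C\sigma^{1/8}}s+2\zeta,\qquad(\mathbb Ev^2)^{1/2}\le\frac{\sqrt w+C\sigma^{1/8}}s+2\zeta.$$

Let $\delta\ge w+\sigma^{1/9}$. The first bound gives $\Gamma(1/\sigma)>1/\sigma$. The second, together with $\Gamma\le\sigma^{-2}$, gives $\delta\,\Gamma'(s)\le w+C\sigma^{1/8}<\delta$ whenever $s\ge1/\sigma$ and $\Gamma(s)\le s$. Thus $s_+$ is the only fixed point in $[1/\sigma,\infty)$, and Assumption 2.2 holds.

Let $\delta_c$ be the infimum of those $\delta\ge w+\sigma^{1/9}$ for which some minimizer of $\mathcal R$ is at least $1/\sigma$. By monotonicity of the minimizers, $s_+$ is the unique minimizer for $\delta>\delta_c$. For $\delta<\delta_c$, every minimizer is smaller than $s_+$. Theorem 4.1 now gives conclusions (a) and (b).

To locate $\delta_c$, recall that $\frac12\int_0^s\operatorname{mmse}$ is the mutual information between $b$ and $y$ (Guo et al., 2005). Hence
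$$2\mathcal R(s)=\delta\sigma^2s-\delta\log s+w\log(1+s)+(1-w)\log(1+s\zeta)+2I(\tau;y).$$
Here $0\le I(\tau;y)\le H_w$, the entropy of $\tau$. Since $\mathbb E\pi(1-\pi)\le Cu^{1/4}$, we have $I(\tau;y)\to H_w$ uniformly over $s\ge1/\sigma$ as $\sigma\to0$. Put $L=\log(1/\sigma)$.

- On $(0,1/\sigma]$ we have $2\mathcal R\ge-(\delta-w)L$, whereas $2\mathcal R(\sigma^{-2})\le\delta+C-2(\delta-w)L$. This gives the upper bound on $\delta_c$.
- On $[1/\sigma,\sigma^{-2}]$ we have $2\mathcal R\ge2H_w-2(\delta-w)L-o(1)$, whereas $2\mathcal R(1)\le\delta\sigma^2+\operatorname{mmse}(0)=w+o(1)$ for bounded $\delta$. Since $2H_w>w$ for $w\le1/2$, this gives the lower bound.

Finally, soft thresholding of $y$ at $\sqrt{2u\log(1/w)}$ shows that $s\operatorname{mmse}(s)$ is at most a universal multiple of $w\log(1/w)$ for $s\le1/\sigma$. A fixed point in this range would satisfy $\delta(1-\sigma)\le s\operatorname{mmse}(s)$. This proves the last claim. ∎

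**Proof of Theorem 4.3.** The procedure is a discretized localization in the manner of El Alaoui et al. (2022). Fix a small $\eta>0$, a horizon $T=\eta^{-2}$ and a small step $\iota$ dividing $T$. Let $\tilde z_0=0$, and let $\tilde x_0$ be the output of blind AMP at $t=0$. For $0\le i<T/\iota$, obtain $\tilde x_{i+1}=(\tilde m_{i+1},\tilde\gamma_{i+1})$ from $\tilde x_i$ by a fixed number of gradient steps on $F_{i\iota,\tilde z_i}$, and put
$$\tilde z_{i+1}=\tilde z_i+\iota\,\tilde m_{i+1}+\bar B_{(i+1)\iota}-\bar B_{i\iota}.$$
Return $\beta_0=\tilde z_{T/\iota}/T$.

For the analysis, let $\beta\sim\mu(\cdot\mid\mathcal C)$, where $\mathcal C$ is the only cluster, and take $\bar B$ to be the innovation process of $z_t$. The following three statements hold outside an event of probability $e^{-cp}$.

- The path $x_t$ of Lemma B.2 exists.
- It moves by at most $C_T\sqrt{\iota p}$ in each step, by (R).
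- $\int_0^T|m^{\mathcal C}(t,z_t)-\hat m_t|\,dt\le\sqrt{\iota p}$. This follows from Markov's inequality and the first bound in (B.10), whose proof applies on any fixed time interval.

Put $\Delta_i=|\tilde z_i-z_{i\iota}|/\sqrt p$. Suppose that $\Delta_i\le\rho^2/2$ and $|\tilde x_i-x_{i\iota}|\le\rho\sqrt p/4$, as is true for $i=0$. By (R), $F_{i\iota,\tilde z_i}$ has a critical point within $\Delta_i\sqrt p/(2\rho)$ of $x_{i\iota}$. The Hessian lies between $2\rho I$ and $C_TI$ on the surrounding ball, so gradient descent with a small constant step contracts toward that point. A bounded number of steps gives
$$|\tilde x_{i+1}-x_{i\iota}|\le\big(\Delta_i/(2\rho)+\sqrt\iota\big)\sqrt p.$$
Consequently,
$$\Delta_{i+1}\le\Big(1+\frac\iota{2\rho}\Big)\Delta_i+C_T\iota^{3/2}+\frac1{\sqrt p}\int_{i\iota}^{(i+1)\iota}|m^{\mathcal C}(t,z_t)-\hat m_t|\,dt.$$
The discrete Grönwall inequality gives $\Delta_i\le C_T\sqrt\iota$, which closes the induction for small $\iota$. Since $z_T/T-\beta=B_T/T$, we obtain $|\beta_0-\beta|\le3\eta\sqrt p$ outside an event of probability $e^{-cp}$. By Markov's inequality this also holds conditionally on the data, except for data of probability at most $e^{-cp}$.

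By (4.1), $|\partial_b\log\mathbb P(\tau_j\mid\beta_j=b)|\le C|b|$. On the event just described, it follows that $\mathbb P(\tau\mid\beta_0)\le e^{C\eta p}\,\mathbb P(\tau\mid\beta)$ for every $\tau$, with $C$ independent of $\eta$. Thus the law of the first iterate of $\tau$ is within $e^{-cp}$ in total variation of a law with density $g_1\le M=4e^{C\eta p}$.

The constant in $\eta_p=e^{-cp}$ from Theorem 4.1 does not depend on $\eta$. We may therefore choose $\eta$ so that $M^2\eta_p$ is exponentially small. The theorem now follows from (C.2) and Pinsker's inequality. ∎
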